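\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{Pro}{Proposition}
\newtheorem{The}{Theorem}
\newtheorem{Lem}{Lemma}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathcal T}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}

\title{Integrable weight modules of Lorentzian Kac--Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the irreducible integrable modules with finite-dimensional weight spaces over a Kac--Moody algebra whose invariant form has Lorentzian signature, for instance over a symmetrizable hyperbolic algebra or over $E_n$, $n\ge 10$. We prove that the norms of the weights of such a module are bounded from above. We deduce that the modules with no highest or lowest weight are parametrized by finite-dimensional irreducible representations of explicit finite quivers with quadratic relations. Over an arbitrary symmetrizable Kac--Moody algebra we describe, by relations on the zero weight space, the irreducible integrable modules whose weights are sums of roots of one sign. It follows that the classification problem is wild for every hyperbolic algebra of rank two.

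Key words (2020 MSC): Primary 17B67; Secondary 17B10.
\end{abstract}
\maketitle

\section*{Introduction}
This paper deals with the problem of classifying the irreducible integrable modules with finite-dimensional weight spaces over a Kac--Moody algebra of indefinite type. For affine algebras the problem was solved by V.~Chari, \cite{C}, and V.~Chari and A.~Pressley, \cite{CP1}, \cite{CP2}: apart from highest and lowest weight modules there are only loop modules. For modules which need not be integrable, see the works of S.~Fernando, \cite{Fe}, and O.~Mathieu, \cite{M}, in finite type, and of V.~Futorny and A.~Tsylke, \cite{FT}, and I.~Dimitrov and D.~Grantcharov, \cite{DG}, in affine type. In indefinite type one has the adjoint module and, for symmetric Cartan matrices, the vertex operator modules of I.~Frenkel, \cite{Fr}, and R.~Borcherds, \cite{Bo}. Modules with no highest or lowest weight also occur in the physics literature on $E_{11}$, see \cite{BKPPS}. To our knowledge, however, no structure theorem has been available for any algebra of indefinite type. Even the existence of an extremal vector in the sense of M.~Kashiwara, \cite{Ka}, was open.

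The paper \cite{DP} of I.~Dimitrov and I.~Penkov carries the shadow method of \cite{DMP} over to direct limit Lie algebras. Its key observation is that, with no restriction on multiplicities, the roots along which the support is infinite do not depend on the base point, and that these directions govern the shape of the support. We prove the corresponding statement for integrable modules in indefinite type (Theorem \ref{shadow}). In finite type the next step is to confine a support with a missing weight to a half-space; for Futorny's conjecture on the affine analogue see \cite{Bu}. The adjoint module shows that this step fails in indefinite type. We therefore let the shadow record all directions, and we find that in hyperbolic type the half-space is replaced by a region $(\mu,\mu)\le N$. Over a Lorentzian algebra, a growth estimate shows that every irreducible integrable module with finite-dimensional weight spaces is supported in such a region (Theorem \ref{bound}). Over a hyperbolic algebra, one finite multiplicity or one missing weight is enough (Theorem \ref{hyp}). This leads to our main result, Theorem \ref{class}, which parametrizes the modules with no highest or lowest weight by irreducible representations of explicit finitely presented algebras $B_N$.

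We then study the modules whose support, like that of the adjoint module, is pinched at the origin. For them the answer takes a closed form over every symmetrizable Kac--Moody algebra (Theorem \ref{pinched}). They come in continuous families, and for every hyperbolic algebra of rank two their classification contains that of irreducible pairs of matrices (Theorem \ref{wild}). Thus Theorem \ref{class} cannot in general be replaced by a list. Two questions are left open. We do not obtain a full classification for signatures other than the Lorentzian one. For $E_n$, where Theorem \ref{class} does apply, we do not know whether the irreducible $B_N$-modules can be listed.

The paper is divided as follows:

1. Generalities on integrable modules and mixed weights.

2. The shadow of an integrable module.

3. Weight multiplicities and the bound on norms.

4. The classification theorem.

5. Pinched modules.

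Appendix. A computation for $sl(2)$.

\section{Generalities on integrable modules and mixed weights}
We work over $\C$ and use \cite{K2} as our reference for Kac--Moody algebras. Throughout, $A=(a_{ij})$ is an indecomposable symmetrizable generalized Cartan matrix of size $n\ge2$, with a realization $(\h,\{\alpha_i\},\{\alpha_i^\vee\})$, $\langle\alpha_j,\alpha_i^\vee\rangle=a_{ij}$. Let $\tilde\g=\tilde\n^-\oplus\h\oplus\tilde\n^+$ be the Lie algebra generated by $\h$ and by elements $e_i,f_i$ of weights $\alpha_i,-\alpha_i$, subject to $[e_i,f_j]=\delta_{ij}\alpha_i^\vee$. For $i\ne j$ the {\it Serre elements} are
$$
\sigma^+_{ij}:=(\ad e_i)^{1-a_{ij}}e_j,\qquad \sigma^-_{ij}:=(\ad f_i)^{1-a_{ij}}f_j .
$$
The first commutes with all $f_k$ and the second with all $e_k$. By the Gabber--Kac theorem, \cite[Theorem 9.11]{K2}, the Kac--Moody algebra $\g$ is the quotient of $\tilde\g$ by the ideal they generate.

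We write $Q$ for the root lattice, $Q_+:=\sum\Z_{\ge0}\alpha_i$, $V:=\R\otimes Q$, $W$ for the Weyl group, $s_\gamma$ for the reflection in a real root $\gamma$, and $s_i:=s_{\alpha_i}$. Fix a rational $W$-invariant symmetric form on $V$ with $(\alpha_i,\alpha_i)>0$. The {\it norm} of $\xi\in V$ is $(\xi,\xi)$. We also put $|\sum c_i\alpha_i|:=\sum|c_i|$.

A {\it weight module} is a module $M=\oplus_\mu M^\mu$ on which $\h$ acts diagonally, and $\supp M$ is the set of its weights. It is {\it integrable} if all $e_i$ and $f_i$ act locally nilpotently. In this case $sl(2)$-theory gives, for every real root $\gamma$,
\begin{equation}\label{mono}
\dim M^{\nu-k\gamma}\ge\dim M^\nu\qquad\text{for integers } 0\le k\le\langle\nu,\gamma^\vee\rangle .
\end{equation}

In Sections 1--3 we assume that $A$ is of indefinite type and $\det A\neq0$. The integral weights then form a lattice $P\subset V$, and their norms form a discrete subset of $\R$. We call $A$ {\it Lorentzian} if the form has signature $(n-1,1)$. Examples are $E_n$ for $n\ge10$ and the {\it hyperbolic} matrices, i.e. the indefinite ones whose proper connected subdiagrams are all finite or affine, see \cite[\S5.10]{K2}.

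By \cite[Theorem 4.3]{K2} there is $\theta=\sum\theta_i\alpha_i\in Q$ with $\theta_i>0$ and $(\theta,\alpha_i)<0$ for all $i$. In particular $(\theta,\theta)<0$. We define the {\it degree} by $d(\xi):=-(\theta,\xi)$, and scale $\theta$ so that $d(P)\subset\Z$. Simple roots have positive degree and non-zero dominant vectors have negative degree.

A vector $\xi\in V$ is {\it mixed} if $d$ takes both positive and negative values on $W\xi$. The mixed vectors form an open $W$-invariant cone. Let $\Xi$ be the compact set of all $\xi$ with $|\xi|=1$ which are orthogonal to some point of one of the segments $[\theta,s_i\theta]$.

\begin{Lem}\label{mixed}
{\rm (i)} An integral weight is mixed iff it is conjugate neither to a dominant nor to an antidominant weight.

{\rm (ii)} A vector is mixed iff it is conjugate to an element of $\R_{>0}\Xi$.

{\rm (iii)} If $A$ is Lorentzian, there is $c_0>0$ such that $(\xi,\xi)\ge c_0|\xi|^2$ on $\R_{>0}\Xi$.
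\end{Lem}

{\it Proof.} (i) If $\mu$ is dominant, then $d(w\mu)\le d(\mu)\le0$ for all $w\in W$. Conversely, if $d\le0$ on $W\mu$, then $d$ attains its maximum there, and a point of maximum is dominant. The same applies to $-\mu$.

(ii) If $\xi$ is mixed, then $d(w\xi)\ge0\ge d(s_iw\xi)$ for some $w$ and $i$, so $w\xi\in\R_{>0}\Xi$. Conversely, suppose that $\xi\in\Xi$ is not mixed, say $d\le0$ on $W\xi$. Then $d$ vanishes at $\xi$ or at some $s_i\xi$. This point is a maximum of $d$ on $W\xi$. It is therefore a non-zero dominant vector of degree zero, which is impossible.

(iii) The norm is convex along $[\theta,s_i\theta]$, hence negative on this segment. The orthogonal complement of a vector of negative norm is positive definite. So the norm is positive on the compact set $\Xi$.
\qed

\begin{Lem}\label{top}
Let $M$ be an irreducible integrable module with no highest or lowest weight. For every $\nu\in\supp M$ there is a mixed weight of $M$ of norm at least $(\nu,\nu)$.
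\end{Lem}

{\it Proof.} Assume the contrary. By symmetry we may take $\nu$ dominant. Among the dominant weights of $M$ of norm at least $(\nu,\nu)$ choose $\lambda$ of maximal degree. Some $\lambda+\alpha_i$ is a weight of $M$. Its norm exceeds that of $\lambda$, so it is not mixed. Since $d(s_i(\lambda+\alpha_i))<d(\lambda)\le0$, it is conjugate to a dominant weight. The degree of the latter is at least $d(\lambda+\alpha_i)>d(\lambda)$, a contradiction.
\qed

\section{The shadow of an integrable module}
A set $S\subset P$ is {\it saturated} if $\nu-k\gamma\in S$ whenever $\nu\in S$, $\gamma$ is a real root and $k$ is an integer with $0\le k\le\langle\nu,\gamma^\vee\rangle$. By (\ref{mono}), the set $\{\mu\mid\dim M^\mu>m\}$ is saturated for every integrable $M$ and every $m\ge0$.

We define the {\it shadow} $K(S)$ of a non-empty saturated set $S$ as the set of limits of sequences $t_k\mu_k$ with $\mu_k\in S$, $t_k>0$ and $t_k\to0$. It is a closed $W$-invariant cone, in general not convex. It contains every root along which $S$ is infinite from some base point. Saturation gives
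\begin{equation}\label{seg}
\xi\in K(S)\ \Longrightarrow\ [\xi,s_\gamma\xi]\subset K(S)\quad\text{for every real root }\gamma .
\end{equation}

\begin{Lem}\label{hole}
If $S$ is properly contained in a coset $\lambda+Q$, then $K(S)\ne V$.
\end{Lem}

{\it Proof.} Call the points of $(\lambda+Q)\setminus S$ {\it holes}. If $\mu$ is a hole and $\gamma$ is a real root with $(\mu,\gamma)\ge0$, then all $\mu+k\gamma$, $k\ge0$, are holes.

Call $\xi\neq0$ an {\it exit} if $\mu_k/k\to\xi$ for some sequence of holes $\mu_k$. One of $\pm\alpha_1$ is an exit. If $\xi$ is an exit and $\varepsilon(\xi,\alpha_i)>0$ with $\varepsilon=\pm1$, then $\xi+t\varepsilon\alpha_i$ is an exit for every $t>0$, because $\mu_k+\lfloor tk\rfloor\varepsilon\alpha_i$ is a hole for large $k$. Suppose that $\xi$ is orthogonal to some simple root. As the diagram is connected, there are adjacent $i,j$ with $(\xi,\alpha_i)\ne0=(\xi,\alpha_j)$. For small $t$ the above move then reduces the number of simple roots orthogonal to $\xi$. Hence there is an exit $\xi$ with $\varepsilon_i(\xi,\alpha_i)>0$ for all $i$ and suitable signs $\varepsilon_i$.

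Choose $\tau>0$ so that these inequalities persist on the box $\xi+\sum_i[0,2\tau]\varepsilon_i\alpha_i$, and let $\mu_k$ be holes with $\mu_k/k\to\xi$. Adding one root at a time, we see that for large $k$ all points
$$
\mu_k+\sum_i l_i\varepsilon_i\alpha_i,\qquad l_i\in\Z,\quad 0\le l_i\le2\tau k,
$$
are holes. Put $\eta:=\xi+\tau\sum\varepsilon_i\alpha_i$. Suppose that $t_r\nu_r\to\eta$ with $\nu_r\in\lambda+Q$ and $t_r\to0^+$. For $k=\lfloor1/t_r\rfloor$ we get $(\nu_r-\mu_k)/k\to\tau\sum\varepsilon_i\alpha_i$, so $\nu_r$ is a hole for large $r$. Thus $\eta\notin K(S)$.
\qed

For $\xi\in V$ let $C(\xi)$ be the convex cone generated by the real roots $\gamma$ with $(\xi,\gamma)>0$.

\begin{Lem}\label{open}
If $\xi\in K(S)$ is an interior point of $C(\xi)$, then it is an interior point of $K(S)$.
\end{Lem}

{\it Proof.} Write $\xi$ as a finite sum $\sum x_r\gamma_r$, where $x_r>0$, $(\xi,\gamma_r)>0$, and the real roots $\gamma_r$ span $V$. For small $\epsilon>0$, repeated use of (\ref{seg}) shows that $K(S)$ contains all vectors $\xi-\sum t_r\gamma_r$ with $0\le t_r\le2\epsilon x_r$. They fill a neighbourhood of $(1-\epsilon)\xi$, and $K(S)$ is a cone.
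\qed

\begin{The}\label{shadow}
Let $S$ be a non-empty saturated set properly contained in a coset of $Q$.

{\rm (i)} $K(S)$ contains no real root.

{\rm (ii)} If $A$ is hyperbolic, then $K(S)$ contains no vector of positive norm, and the norm is bounded from above on $S$.
\end{The}

{\it Proof.} (i) It suffices to consider a simple root $\alpha_i$. For $j\ne i$ take a shortest path $i,i_1,\dots,i_r=j$ in the diagram and put $\gamma_j:=-s_{i_r}\cdots s_{i_2}\alpha_{i_1}$. This root is a combination of $\alpha_{i_1},\dots,\alpha_{i_r}$ with negative coefficients. Hence $\alpha_i$ and the $\gamma_j$ span $V$. Both $\gamma_j$ and $-s_i\gamma_j$ have positive product with $\alpha_i$, and their sum is a positive multiple of $\alpha_i$. So $\alpha_i$ is an interior point of $C(\alpha_i)$.

Suppose that $\alpha_i\in K(S)$. By Lemma \ref{open}, for any $\eta\in V$ we have $\eta+t\alpha_i\in K(S)$ for large $t$. Then $\eta\in K(S)$ by (\ref{seg}). This contradicts Lemma \ref{hole}.

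(ii) The orthogonal complement of a fundamental weight is spanned by a proper subdiagram, so it is positive semidefinite. Therefore the fundamental weights lie in the convex cone $\{(\xi,\xi)\le0,\ d(\xi)\le0\}$, and no dominant vector has positive norm.

Let $Z$ be the closed cone of limits of sequences $t_k\gamma_k$, with $\gamma_k$ real roots and $t_k\to0^+$. Then $Z=-Z$, and $Z$ consists of isotropic vectors. We recall why it contains all of them. Suppose that $z\notin Z$ is isotropic and $d(z)>0$. Then $(z,\cdot)$ is negative on the compact set $Z_1:=\{\zeta\in Z\mid d(\zeta)=1\}$. For small $\epsilon>0$, the vector $\eta:=\epsilon\theta-z$ has positive norm and $(\eta,\cdot)$ is positive on $Z_1$. Hence $(\eta,\gamma)>0$ for all but finitely many positive real roots $\gamma$. It follows that $\eta$ is conjugate to a dominant vector, cf.\ \cite[Proposition 3.12]{K2}, which is impossible.

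Now let $(\xi,\xi)>0$. The vectors $p\in\xi^\perp$ with $(p,p)=-(\xi,\xi)$ span $\xi^\perp$. The vectors $\xi\pm p$ are isotropic and have positive product with $\xi$, so they lie in the closure of $C(\xi)$. Thus $\xi$ is interior to this closure, and by convexity to $C(\xi)$. By Lemma \ref{open}, $K(S)$ meets the set of vectors of positive norm in an open and closed subset. Every connected component of that set contains $\alpha_1$ or $-\alpha_1$. By (i) the intersection is empty.

Finally, suppose that $S$ contains weights of arbitrarily large norm. They are mixed by Lemma \ref{mixed}(i), and we may conjugate them into $\R_{>0}\Xi$. Then $K(S)$ meets $\Xi$. By Lemma \ref{mixed}(iii) this contradicts what we have just proved.
\qed

By (i), an irreducible integrable module either has a full coset of $Q$ as its support, or has only finite strings along real roots. This is the counterpart of the alternative between cuspidal and finite integrable modules in \cite{DP}.

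\section{Weight multiplicities and the bound on norms}
The next proposition converts the growth of $\g$ into local growth of any weight module.

\begin{Pro}\label{box}
There is a constant $c_1$, depending only on $A$, with the following property. If $M$ is a weight $\g$-module, $0\ne\nu\in\supp M$ and $m\ge1$, then $\dim M^{\nu+\kappa}>m$ for some $\kappa\in Q$ with $|\kappa|\le c_1(1+\log m)$.
\end{Pro}

{\it Proof.} All $k\theta$, $k\ge1$, are imaginary roots, \cite[Theorem 5.4]{K2}. Since $(\theta,\theta)<0$, the Lie algebra $\oplus_{k\ge1}\g^{k\theta}$ is free on homogeneous generators, \cite[Corollary 11.12]{K2}. Being infinite-dimensional, it has at least two generators. Let $\beta$ be the sum of the weights of two of them. Witt's formula gives $\dim\g^{l\beta}\ge2^l$ for all large $l$.

Choose $k$ with $\langle\nu,\alpha_k^\vee\rangle\ne0$ and let $0\ne x\in\g^{l\beta}$. No non-zero vector of a positive root space commutes with all $f_i$, \cite[Lemma 1.5]{K2}. So $l|\beta|$ brackets with suitable $f_i$ turn $x$ into a non-zero multiple of a simple coroot. The identity $[f_j,[e_j,\alpha_i^\vee]]=a_{ij}\alpha_j^\vee$ lets us pass to an adjacent coroot. Thus at most $\ell:=l|\beta|+2n$ brackets with Chevalley generators turn $x$ into a non-zero multiple of $\alpha_k^\vee$.

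Expanding the brackets, we write $\alpha_k^\vee$ as a combination of products $u'xu$, where $u$ is a monomial of length at most $\ell$ in the generators. As $\alpha_k^\vee M^\nu\neq0$, the action map
$$
\g^{l\beta}\longrightarrow\bigoplus_{\kappa\in Q,\ |\kappa|\le\ell}\Hom(M^{\nu+\kappa},M^{\nu+\kappa+l\beta})
$$
is injective. If $\dim M^{\nu+\kappa}\le m$ whenever $|\kappa|\le2\ell$, we obtain $2^l\le(2\ell+1)^nm^2$. This fails for $l=\lceil c(1+\log m)\rceil$ if the constant $c$ is large enough.
\qed

\begin{The}\label{bound}
Let $A$ be Lorentzian. There are a finite set $F\subset P$ and a constant $c_2$ such that the following holds for every $m\ge1$ and every integrable module $M$ with $\dim M^\mu\le m$ for $\mu\in F$.

{\rm (i)} Each mixed weight of $M$ has multiplicity at most $m$ and norm at most $c_2(1+\log m)^2$. The mixed weights of $M$ form finitely many $W$-orbits.

{\rm (ii)} If $M$ is irreducible, the norm attains a maximum on $\supp M$. If $\lambda$ is a point of maximum, the non-zero vectors of $M^\lambda$ are extremal: they are killed by $\g^\gamma$ for every real root $\gamma$ with $(\lambda,\gamma)\ge0$.
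\end{The}

{\it Proof.} (i) By Lemma \ref{mixed}(ii) and compactness, there is $\epsilon>0$ such that
\begin{equation}\label{near}
\nu\in\R_{>0}\Xi,\quad|\kappa|\le\epsilon|\nu|\ \Longrightarrow\ \nu+\kappa\text{ is mixed}.
\end{equation}
Let $F$ consist of all $\mu\in P$ such that either $|\mu|\le1/\epsilon$, or $|\langle\mu,\alpha_i^\vee\rangle|\le1$ for all $i$.

We prove that $\dim M^\nu\le m$ for all mixed $\nu\in P$ by induction on the norm. This is legitimate, since these norms are positive and form a discrete set. We may assume that $\nu\in\R_{>0}\Xi$ and $\nu\notin F$. Then $\langle\nu,\gamma^\vee\rangle\ge2$ for some $\gamma=\pm\alpha_i$. The weight $\nu-\gamma$ has smaller norm and is mixed by (\ref{near}). By (\ref{mono}), $\dim M^\nu\le\dim M^{\nu-\gamma}\le m$.

Now let $\nu\in\R_{>0}\Xi$ be a weight of $M$. By (\ref{near}), $\dim M^{\nu+\kappa}\le m$ whenever $|\kappa|\le\epsilon|\nu|$. Proposition \ref{box} forces $\epsilon|\nu|\le c_1(1+\log m)$. The remaining assertions follow from Lemma \ref{mixed}(ii).

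(ii) If $M$ has a highest or a lowest weight, that weight has maximal norm, \cite[Proposition 11.4]{K2}. Otherwise apply (i) and Lemma \ref{top}. If $(\lambda,\gamma)\ge0$, then $\lambda+\gamma$ has larger norm than $\lambda$ and is not a weight.
\qed

For hyperbolic algebras the shadow allows a much weaker hypothesis.

\begin{The}\label{hyp}
Let $A$ be hyperbolic and let $M$ be an integrable module with $\supp M\subset\lambda+Q$. Then either $\dim M^\mu=\infty$ for all $\mu\in\lambda+Q$, or the norm is bounded from above on $\supp M$.
\end{The}

{\it Proof.} Suppose that $\dim M^\mu\le m$ for some $\mu\in\lambda+Q$ and some $m\ge1$. By Theorem \ref{shadow}(ii), there is $N$ such that all weights of multiplicity greater than $m$ have norm at most $N$. A weight of $M$ of positive norm is conjugate to some $\nu\in\R_{>0}\Xi$. Proposition \ref{box} gives $\kappa$ with $|\kappa|\le c_1(1+\log m)$ and $(\nu+\kappa,\nu+\kappa)\le N$. Since $(\nu,\nu)\ge c_0|\nu|^2$, this bounds $|\nu|$.
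\qed

{\bf Example 1.} Let $A$ be symmetric, with $(\alpha_i,\alpha_i)=2$, and let $\lambda\in P$ have norm $N$. By \cite{Fr} and \cite{Bo}, $\g$ acts on the lattice vertex algebra module attached to $\lambda+Q$ and preserves conformal weights. The subspace of conformal weight $N/2$ is an integrable module in which $\mu\in\lambda+Q$ has multiplicity $p_n\big((N-(\mu,\mu))/2\big)$, where $p_n$ counts partitions in $n$ colours. As $\log p_n(k)=O(\sqrt k)$, the exponent $2$ in Theorem \ref{bound}(i) cannot be lowered.

The same modules show that the signature matters. If the form has two negative directions, we can take $\lambda\in\theta^\perp$ of very large negative norm. Then $\lambda$ is mixed, and the descent in the proof of Theorem \ref{bound} never reaches $F$. So the irreducible subquotient containing $\lambda$ has infinitely many orbits of mixed weights.

\section{The classification theorem}
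We first reconstruct a module from finitely many degrees. This is a module version of Kac's passage from a local to a graded Lie algebra, \cite{K1}. Up to the end of Lemma \ref{serre}, $A$ may be of any type, all weights lie in a fixed subgroup of $\h^*$ containing $Q$, and $d$ is any homomorphism from this subgroup to $\Z$ with $d_i:=d(\alpha_i)>0$. Put $d_*:=\max d_i$ and $M_k:=\oplus_{d(\mu)=k}M^\mu$.

Let $R\ge d_*$ be an integer. A {\it slab} of width $R$ is a space $E=\oplus_{|d(\mu)|\le R}E^\mu$ with maps $e_i:E^\mu\to E^{\mu+\alpha_i}$ and $f_i:E^{\mu+\alpha_i}\to E^\mu$, defined when both degrees lie in $[-R,R]$, such that
\begin{equation}\label{rel}
e_if_j-f_je_i=\delta_{ij}\langle\mu,\alpha_i^\vee\rangle\ \text{ on }E^\mu\qquad\text{if }-R+d_j\le d(\mu)\le R-d_i .
\end{equation}
The {\it truncation} $\oplus_{|k|\le R}M_k$ of a weight $\tilde\g$-module is a slab.

\begin{Lem}\label{slab}
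Truncation is a bijection from the isomorphism classes of irreducible weight $\tilde\g$-modules with non-zero truncation onto those of irreducible slabs. If the slab of $M$ is finite-dimensional, so is every $M_k$.
\end{Lem}

{\it Proof.} We claim that a subslab $E'$ of the truncation of a weight module generates a submodule whose truncation is $E'$. Consider a word in the $e_i,f_i$, applied to a homogeneous vector, whose initial and final degrees lie in $[-R,R]$. If an intermediate degree exceeds $R$, the word contains a factor $f_je_i$ passing through its largest degree. Replace this factor by $e_if_j-\delta_{ij}\alpha_i^\vee$. The new intermediate degree is smaller but exceeds $R-2d_*\ge-R$. So the sum of $\max(0,|k|-R)$ over the intermediate degrees $k$ decreases. Degrees below $-R$ are treated in the same way. The word is thus a combination of words which stay in $[-R,R]$, and the claim follows.

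Hence a non-zero truncation of an irreducible module is irreducible. If $M$ and $M'$ are irreducible and have isomorphic non-zero truncations, the graph of an isomorphism generates a proper submodule of $M\oplus M'$ which projects onto both summands. So $M\simeq M'$.

Conversely, let $E$ be an irreducible slab. Suppose that it has been extended to the degrees $[p,q]\supset[-R,R]$, so that all relations (\ref{rel}) which make sense in this range hold. Put
$$
E_{q+1}:=\bigoplus_ie_i\otimes E_{q+1-d_i},\qquad e_ix:=e_i\otimes x,\qquad f_j(e_i\otimes x):=e_if_jx-\delta_{ij}\alpha_i^\vee x .
$$
The new relations hold by definition. We extend to degree $p-1$ symmetrically. Iterating, we obtain a $\tilde\g$-module which is generated by $E$ and has truncation $E$. Its quotient by the largest submodule with zero truncation is irreducible. The last assertion is clear from the construction.
\qed

Let $M$ be an irreducible weight $\tilde\g$-module and let $\lambda\in\supp M$. Since $M=U(\tilde\n^\mp)U(\tilde\n^\pm)v$ for every non-zero weight vector $v$, we have
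\begin{equation}\label{pbw}
\begin{aligned}
&M_k=\textstyle\sum_if_iM_{k+d_i}&&\text{for }k<d(\lambda),\\
&\{x\in M_k\mid f_ix=0\text{ for all }i\}=0&&\text{for }k>d(\lambda).
\end{aligned}
\end{equation}
The mirror statements hold for the $e_i$.

\begin{Lem}\label{serre}
Let $M$ and $\lambda$ be as above, and let $J$ be a set of at least $d_*$ consecutive integers containing $d(\lambda)$. If the Serre elements kill $M_k$ for all $k\in J$, then $M$ is a $\g$-module. If in addition all $e_i,f_i$ act nilpotently on a non-zero vector, then $M$ is integrable.
\end{Lem}

{\it Proof.} The element $\sigma^+_{ij}$ commutes with all $f_l$. It kills the degrees below $J$ by the first line of (\ref{pbw}) and descending induction. If $x$ has degree above $J$, then $f_l\sigma^+_{ij}x=\sigma^+_{ij}f_lx=0$ by ascending induction, so $\sigma^+_{ij}x=0$ by the second line. The case of $\sigma^-_{ij}$ is symmetric. As $\ad e_i$ and $\ad f_i$ are locally nilpotent on $\g$, the vectors on which $e_i$, respectively $f_i$, acts nilpotently form a submodule.
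\qed

Let now $A$ be Lorentzian, let $d$ be the degree of Section 1, and fix $N>0$. Put $P_N:=\{\mu\in P\mid(\mu,\mu)\le N\}$. Since $\theta^\perp$ is positive definite, $P_N$ has finitely many elements of each degree. It meets each line $\mu+\Z\alpha_i$ in a finite, possibly empty, interval.

By Lemma \ref{mixed} there is an integer $R_0\ge d_*$ such that every mixed element of $P_N$ has a conjugate in the finite set
$$
\Omega_0:=\{\mu\in P_N\mid|d(\mu)|\le R_0\}.
$$
Fix an integer $R\ge R_0+d_*$ such that
\begin{equation}\label{width}
|d(\nu)|\le R-d_*\quad\text{for all }\nu\in P_N\text{ on the lines }\mu+\Z\alpha_i,\ \mu\pm\alpha_j+\Z\alpha_i\quad(\mu\in\Omega_0).
\end{equation}
Consider the finite quiver with vertex set $\Omega:=\{\mu\in P_N\mid|d(\mu)|\le R\}$ and with arrows $e_i:\mu\to\mu+\alpha_i$ and $f_i:\mu+\alpha_i\to\mu$ between its vertices. We define $B_N$ as its path algebra modulo the relations (\ref{rel}), in which a path through a weight outside $P_N$ is read as zero. Thus $B_N$-modules are the slabs of width $R$ supported in $P_N$. Let $\mathcal E_N$ be the set of isomorphism classes of irreducible $B_N$-modules $E$ such that $E^\lambda\ne0$ for some mixed $\lambda\in\Omega_0$ of norm $N$.

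\begin{The}\label{class}
Let $A$ be Lorentzian.

{\rm (i)} Consider the irreducible integrable modules which have no highest or lowest weight and whose weights have maximal norm $N$. Truncation is a bijection from their isomorphism classes onto $\mathcal E_N$. We denote its inverse by $E\mapsto M(N,E)$.

{\rm (ii)} The irreducible integrable $\g$-modules with finite-dimensional weight spaces are exactly the irreducible integrable highest and lowest weight modules and the pairwise non-isomorphic modules $M(N,E)$ with $N>0$, $E\in\mathcal E_N$ and $\dim E<\infty$.

{\rm (iii)} Let $A$ be hyperbolic. An irreducible integrable module with no highest or lowest weight is either some $M(N,E)$, or has infinite multiplicity at every point of a coset of $Q$.
\end{The}

{\it Proof.} (i) By Lemma \ref{top}, the maximal norm is attained at a mixed weight, which we may take in $\Omega_0$. So by Lemma \ref{slab} truncation is an injection into $\mathcal E_N$.

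Conversely, let $E\in\mathcal E_N$, and let $M$ be the irreducible $\tilde\g$-module with truncation $E$. Then
\begin{equation}\label{inside}
\nu\in\supp M,\quad|d(\nu)|\le R\ \Longrightarrow\ \nu\in P_N .
\end{equation}
Fix $\mu\in\Omega_0$ and $i\ne j$. Let $L$ be the sum of the spaces $M^\nu$ over $\nu\in P_N\cap(\mu+\Z\alpha_i)$, and let $L'$ be the same sum over $P_N\cap(\mu+\alpha_j+\Z\alpha_i)$. By (\ref{width}) and (\ref{inside}), both spaces are stable under $e_i$ and $f_i$, and $e_jL\subset L'$. The $sl(2)$-module $\Hom(L,L')$ has only finitely many weights. Its element $e_j$ has weight $a_{ij}$ and is killed by $f_i$. Hence $\sigma^+_{ij}L=0$, and likewise $\sigma^-_{ij}L=0$. Also $e_i$ and $f_i$ are nilpotent on $L$. By Lemma \ref{serre} with $J=[-R_0,R_0]$, $M$ is an integrable $\g$-module.

It remains to prove that $\supp M\subset P_N$. If not, by (\ref{inside}) and symmetry we may assume that $M$ has a weight $\nu\notin P_N$ with $d(\nu)>R$. Choose such a $\nu$ of minimal degree.

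Suppose that $\langle\nu,\alpha_i^\vee\rangle>0$ for some $i$. Then $s_i\nu$ is a weight outside $P_N$ of smaller degree, so $d(s_i\nu)<-R$. The string from $s_i\nu$ to $\nu$ consists of weights of $M$. It contains a weight $\mu$ with $|d(\mu)|\le d_*$, and $\mu\in\Omega_0$ by (\ref{inside}). By (\ref{width}), the first point outside $P_N$ on the way from $\mu$ to $\nu$ has degree in $[-R,R]$. This contradicts (\ref{inside}).

Therefore $\nu$ is antidominant. Each $\nu-\alpha_i$ then has larger norm and smaller positive degree, so it is not a weight. Thus all $f_i$ kill $M^\nu$, contrary to (\ref{pbw}). This proves that $\supp M\subset P_N$. Since $M$ has a mixed weight, it has no highest or lowest weight.

(ii) Let $M$ have finite-dimensional weight spaces and no highest or lowest weight. By Theorem \ref{bound}(ii) its weights have a maximal norm $N$, and $N>0$ by Lemmas \ref{mixed} and \ref{top}. So $M\simeq M(N,E)$, and $\dim E<\infty$ because $\Omega$ is finite. The converse follows from Lemma \ref{slab}.

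(iii) This follows in the same way from (i) and Theorem \ref{hyp}.
\qed

\section{Pinched modules}
In this section $A$ may be of any type and signature. We call a weight module $M$ {\it pinched} if
$$
0\in\supp M\subset Q_+\cup(-Q_+).
$$
Put $k_i:=1+\min\{\lfloor|a_{ij}|/2\rfloor\mid a_{ij}<0\}$. Let $\T$ be the algebra with generators $\pi_i^k$, where $1\le i\le n$ and $0\le k\le k_i$, and the following relations. For each $i$, the $\pi_i^k$ are orthogonal idempotents with sum $1$. With $T_j:=\sum_kk(k+1)\pi_j^k$, we require
\begin{equation}\label{T}
\pi_i^k\,T_j\,\pi_i^l=\delta_{kl}\,\frac{k\,|a_{ji}|}{4k-2}\,\pi_i^k\qquad\text{for }i\ne j,\quad k+l>|a_{ij}| .
\end{equation}
Each $\pi_i^k$ is a polynomial in $T_i$, so the $T_i$ generate $\T$.

\begin{The}\label{pinched}
The assignment $M\mapsto M^0$, with $T_i$ acting as $f_ie_i$, is a bijection from the isomorphism classes of irreducible pinched integrable $\g$-modules onto those of irreducible $\T$-modules. The weight spaces of $M$ are all finite-dimensional iff $M^0$ is.
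\end{The}

{\it Proof.} Let $M$ be any pinched $\tilde\g$-module, let $i\ne j$, and consider the $sl(2)$-module $L:=\oplus_{x\in\Z}M^{x\alpha_i}$. For $x<0$ the space $M^{x\alpha_i}$ is killed by $e_j$, and for $x>0$ it is killed by $f_j$. So for $x\ne0$ the operator $f_je_j$ acts on it by the scalar $|a_{ji}|\max(x,0)$. Since $e_i$ commutes with $f_j$,
\begin{equation}\label{fs}
f_j\sigma_{ij}^+=(\ad e_i)^{1-a_{ij}}(f_je_j).
\end{equation}
If $M$ is an integrable $\g$-module, the left side vanishes. Lemma \ref{sl2} of the Appendix then shows that $M^0$ is a $\T$-module.

We use slabs of width $1$, with $d$ the height on $Q$. For a $\T$-module $E$ define a slab $\hat E$ by $\hat E^0:=E$ and $\hat E^{\pm\alpha_i}:=T_iE$, all other components being zero. The maps $\hat E^{\pm\alpha_i}\to E$ are the inclusions, and the maps $E\to\hat E^{\pm\alpha_i}$ are given by $T_i$. The relations (\ref{rel}) clearly hold. The former maps are injective and the latter are surjective, so $\hat E$ is irreducible iff $E$ is. By $sl(2)$-theory, the truncation of a pinched integrable module $M$ is isomorphic to $\hat E$ with $E=M^0$. In view of Lemma \ref{slab}, it remains to show that for irreducible $E$ the irreducible $\tilde\g$-module $M$ with truncation $\hat E$ is a pinched integrable $\g$-module.

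By (\ref{pbw}), $M=U(\tilde\n^+)E+U(\tilde\n^-)E$, so $M$ is pinched. For $u\in\pi_i^kE$ we have
$$
f_ie_i^{r+1}u=\big(k(k+1)-r(r+1)\big)e_i^ru .
$$
Thus $e_i^{k+1}u$ is killed by $f_i$. It is killed by the other $f_l$ because $M$ is pinched, so it is zero by (\ref{pbw}). Similarly $f_i^{k+1}u=0$. Hence $L$ is an integrable $sl(2)$-module. Lemma \ref{sl2} and (\ref{fs}) give $f_j\sigma_{ij}^+L=0$.

We prove that $\sigma_{ij}^+M^{x\alpha_i}=0$ by induction on $x$. This space has weight $\alpha_j+(x+1-a_{ij})\alpha_i$, so it is zero if $x+1-a_{ij}<0$. Otherwise it has positive degree. It is killed by $f_j$, by $f_i$ according to the induction hypothesis, and by the other $f_l$ because $M$ is pinched. So it is zero by (\ref{pbw}).

In particular $\sigma_{ij}^+M_0=0$. The definition of $\hat E$ is symmetric in the $e_i$ and the $f_i$, so also $\sigma_{ij}^-M_0=0$. Lemma \ref{serre} with $J=\{0\}$ completes the proof.
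\qed

{\bf Example 2.} Let $\g=so(5)$, with $\alpha_1$ short, and let $M$ be the module of traceless symmetric matrices. Then $M^0$ consists of the traceless matrices ${\rm diag}(x,x,y,y,z)$. The idempotents $\pi_1^2$ and $\pi_2^1$ are the orthogonal projections onto ${\rm diag}(0,0,1,1,-2)$ and ${\rm diag}(1,1,-1,-1,0)$. The squared cosine of the angle between these two vectors is $1/6$. Hence $\pi_1^2T_2\pi_1^2=\frac13\pi_1^2$ and $\pi_2^1T_1\pi_2^1=\pi_2^1$, in agreement with (\ref{T}).

Let $\mathcal P$ be the set of isomorphism classes of irreducible pinched integrable $\g$-modules with finite-dimensional weight spaces.

\begin{The}\label{wild}
{\rm (i)} Let $A$ be simply laced. The non-trivial modules in $\mathcal P$ correspond bijectively to the finite-dimensional irreducible representations of the fundamental group $G$ of the Dynkin diagram.

{\rm (ii)} Let $a_{ij}\le-2$ for all $i\ne j$. The isomorphism classes of finite-dimensional irreducible representations of the free product of $n$ groups of order two inject into $\mathcal P$.

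{\rm (iii)} Let $A$ be any hyperbolic matrix of rank two. The conjugacy classes of irreducible pairs of square matrices inject into $\mathcal P$.
\end{The}

{\it Proof.} (i) Here $\T$ is generated by the idempotents $p_i:=\pi_i^1$. The relations are $p_ip_jp_i=\frac14p_i$ for adjacent $i,j$, and $p_ip_j=0$ for distinct non-adjacent $i,j$. Such algebras and their link with local systems on graphs were studied by A.~Bondal and I.~Zhdanovskiy, \cite{BZ}; we recall the argument.

Sending a closed walk $1,i_1,\dots,i_{r-1},1$ to $2^rp_1p_{i_{r-1}}\cdots p_{i_1}p_1$ defines a surjection $\C G\to p_1\T p_1$. Given a local system with fibres $E_i$ and transport maps $\tau_{ji}$, we let $\T$ act on $\oplus E_i$ as follows: the restriction of $p_j$ to $E_i$ is the identity if $j=i$, is $\frac12\tau_{ji}$ if $j$ is adjacent to $i$, and is zero otherwise. Then $G$ acts on the image of $p_1$ by monodromy, so the surjection is an isomorphism.

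The irreducible $\T$-modules $E$ with $p_1E\ne0$ correspond bijectively to the irreducible $p_1\T p_1$-modules. For them $E=\sum p_iE$, and all $p_iE$ have the same dimension. If $p_1E=0$, then all $p_i$ act by zero and $M$ is trivial.

(ii) Put $\pi_i^k=0$ for $k\ge2$. The relations (\ref{T}) become empty, and the quotient is freely generated by the involutions $1-2\pi_i^1$.

(iii) Let $a:=|a_{12}|\ge b:=|a_{21}|$, so that $ab\ge5$. Put $r:=2$ if $b\ge2$ and $r:=3$ if $b=1$. Then $a\ge2r-1$, and in particular $r\le k_1$. Put $c:=rb/(8r-4)$.

Given an irreducible pair $y,y'$ of operators on a finite-dimensional space $Y$, define operators on $X:=Y\oplus Y$ by
$$
q:=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad z_r:=cq,\qquad z_{r-1}:=\begin{pmatrix}y&1\\1&y'\end{pmatrix}.
$$
The pair $z_r,z_{r-1}$ is irreducible and determines $y,y'$ up to simultaneous conjugacy. Define the remaining $z_k$, $0\le k\le r-2$, by the equation $\sum z_k=1$ and, if $b=1$, the further equation $\sum k(k+1)z_k=a/2$.

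Let $E:=X\oplus\dots\oplus X\oplus qX$, with summands numbered $0,\dots,r$, and let $\pi_1^0,\dots,\pi_1^r$ be the projections onto them. Define $u:X\to E$ and $v:E\to X$ by
$$
u(x):=(x,\dots,x,qx),\qquad v(x_0,\dots,x_r):=\textstyle\sum z_kx_k .
$$
Then $v\pi_1^ku=z_k$ and $vu=1$, so $p:=uv$ is an idempotent. Put $\pi_2^1:=p$ and $\pi_2^0:=1-p$, and let all other generators act by zero. At most two of the relations (\ref{T}) are non-empty. One is $\pi_1^r(2p)\pi_1^r=2c\,\pi_1^r$. The other occurs for $b=1$ and is $pT_1p=\frac a2p$. Both hold by construction.

Thus $E$ is a $\T$-module. The space $pE$ is isomorphic to $X$, with $p\pi_1^kp$ acting as $z_k$, so it is irreducible over $p\T p$. Hence $E$ has exactly one composition factor $E'$ with $pE'\ne0$, and $pE'\simeq X$. Therefore $E'$ determines the pair $y,y'$ up to conjugacy. Theorem \ref{pinched} finishes the proof.
\qed

{\bf Example 3.} For $E_n$, $n\ge10$, the diagram is a tree, so $\mathcal P$ consists of the trivial and the adjoint module. The complete graph on four vertices is a hyperbolic diagram whose fundamental group is free of rank three. For this algebra, the conjugacy classes of irreducible triples of invertible matrices give pairwise non-isomorphic irreducible integrable modules with finite-dimensional weight spaces.

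\section*{Appendix. A computation for $sl(2)$}
Let $e,h,f$ be the standard basis of $sl(2)$, and let $Y_k$ be the module of binary forms of degree $2k$ in variables $y_1,y_2$. Let $L=\oplus_{k\ge0}Y_k\otimes E^k$ be an integrable module with even weights, and let $L_x$ be its subspace on which $h=2x$. Denote by $\pi^k$ the projection of $L_0$ onto its $k$-th isotypic part. On this part $fe$ acts by $k(k+1)$.

\begin{Lem}\label{sl2}
Let $a,b$ be integers, both positive or both zero, and let $T$ be an operator on $L_0$. Let $\Phi$ act as $T$ on $L_0$ and as $b\max(x,0)$ on $L_x$ for $x\ne0$. Then $(\ad e)^{a+1}\Phi=0$ iff the following two conditions hold:

{\rm (i)} $\pi^kT\pi^l=\delta_{kl}\dfrac{kb}{4k-2}\,\pi^k$ whenever $k+l>a$;

{\rm (ii)} if $a>0$, then $\pi^k=0$ whenever $2k>a+2$.
\end{Lem}

{\it Proof.} The equation can be checked separately on each block $\Hom(Y_l,Y_k)\otimes\Hom(E^l,E^k)$. By duality it suffices to treat $l\le k$.

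Let $\phi:Y_l\to Y_k$ be multiplication by $(y_1y_2)^{k-l}$. Every map $Y_l\to Y_k$ of weight zero is uniquely of the form $\phi\circ g(h/2)$, where $g$ is a function on $\{-l,\dots,l\}$. We have $\Hom(Y_l,Y_k)\simeq Y_{k-l}\oplus\dots\oplus Y_{k+l}$, and a vector of weight zero is killed by $(\ad e)^{a+1}$ iff it lies in the sum of the $Y_s$ with $s\le a$. The map $\phi\circ h^r$ lies in the sum of the $Y_s$ with $s\le k-l+r$. Comparing dimensions, we see that $(\ad e)^{a+1}$ kills $\phi\circ g(h/2)$ iff $g$ is the restriction of a polynomial of degree at most $a-(k-l)$.

Let $l<k$. The block of $\Phi$ vanishes outside $L_0$, so $g$ is supported at $0$. A non-zero function of this kind has degree exactly $2l$. Hence there is no condition if $k+l\le a$, and the condition is $\pi^kT\pi^l=0$ otherwise.

Let $l=k$. Then $g(x)=b\max(x,0)+\delta_{x0}t$, where $t$ is the operator $\pi^kT\pi^k$ on $E^k$. There is no condition if $2k\le a$. If $a=b=0$ and $k>0$, the condition is $t=0$. If $a>0$, the differences of $g$ of order $a+1$ must vanish. They do so on intervals not containing $0$. The centred second difference of $\max(x,0)$ is $\delta_{x0}$. So on an interval $[-r,a+1-r]\subset[-k,k]$ with $0\le r\le a+1$, the condition is $\binom{a+1}{r}t=\binom{a-1}{r-1}b$, that is,
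$$
t=\frac{r(a+1-r)}{a(a+1)}\,b .
$$
If $2k=a+1$, then $r=k$. If $2k=a+2$, then $r\in\{k-1,k\}$. In both cases we get $t=kb/(4k-2)$. If $2k>a+2$, then $r$ takes at least three values. The right side then takes at least two values, so the condition is $E^k=0$.
\qed

\begin{thebibliography}{BKPPS}

\bibitem[BZ]{BZ} A. Bondal, I. Zhdanovskiy, Theory of homotopes with applications to mutually unbiased bases, harmonic analysis on graphs, and perverse sheaves, Russian Math. Surveys 76 (2021), 195--259.

\bibitem[Bo]{Bo} R. E. Borcherds, Vertex algebras, Kac--Moody algebras, and the Monster, Proc. Nat. Acad. Sci. USA 83 (1986), 3068--3071.

\bibitem[BKPPS]{BKPPS} G. Bossard, A. Kleinschmidt, J. Palmkvist, C. N. Pope, E. Sezgin, Beyond $E_{11}$, J. High Energy Phys. 2017, no. 5, 020.

\bibitem[Bu]{Bu} T. Bunke, On the support of weight modules for affine Kac--Moody algebras, arXiv:1711.04843.

\bibitem[C]{C} V. Chari, Integrable representations of affine Lie algebras, Invent. Math. 85 (1986), 317--335.

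\bibitem[CP1]{CP1} V. Chari, A. Pressley, New unitary representations of loop groups, Math. Ann. 275 (1986), 87--104.

\bibitem[CP2]{CP2} V. Chari, A. Pressley, Integrable representations of twisted affine Lie algebras, J. Algebra 113 (1988), 438--464.

\bibitem[DG]{DG} I. Dimitrov, D. Grantcharov, Classification of simple weight modules over affine Lie algebras, arXiv:0910.0688.

\bibitem[DMP]{DMP} I. Dimitrov, O. Mathieu, I. Penkov, On the structure of weight modules, Trans. Amer. Math. Soc. 352 (2000), 2857--2869.

\bibitem[DP]{DP} I. Dimitrov, I. Penkov, Weight modules of direct limit Lie algebras, Internat. Math. Res. Notices 1999, no. 5, 223--249.

\bibitem[Fe]{Fe} S. L. Fernando, Lie algebra modules with finite-dimensional weight spaces, I, Trans. Amer. Math. Soc. 322 (1990), 757--781.

\bibitem[Fr]{Fr} I. B. Frenkel, Representations of Kac--Moody algebras and dual resonance models, Lectures in Appl. Math. 21, Amer. Math. Soc., 1985, 325--353.

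\bibitem[FT]{FT} V. Futorny, A. Tsylke, Classification of irreducible nonzero level modules with finite-dimensional weight spaces for affine Lie algebras, J. Algebra 238 (2001), 426--441.

\bibitem[K1]{K1} V. G. Kac, Simple irreducible graded Lie algebras of finite growth, Math. USSR Izv. 2 (1968), 1271--1311.

\bibitem[K2]{K2} V. G. Kac, Infinite dimensional Lie algebras, 3rd ed., Cambridge University Press, 1990.

\bibitem[Ka]{Ka} M. Kashiwara, Crystal bases of modified quantized enveloping algebra, Duke Math. J. 73 (1994), 383--413.

\bibitem[M]{M} O. Mathieu, Classification of irreducible weight modules, Ann. Inst. Fourier 50 (2000), 537--592.

\end{thebibliography}

\end{document}
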